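\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks[4]
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Ac{{\mathcal A}}
\def\Fc{{\mathcal F}}
\def\Hc{{\mathcal H}}
\def\Mc{{\mathcal M}}
\def\Nc{{\mathcal N}}
\def\Pc{{\mathcal P}}
\def\Sc{{\mathcal S}}
\def\Vc{{\mathcal V}}
\def\Zc{{\mathcal Z}}
\def\e{\epsilon}
\def\pa{\partial}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Ent}{Ent}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]

\title[A criterion for comparison on the Wasserstein space]{A necessary and sufficient condition for comparison of viscosity solutions on the Wasserstein space}
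\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly when the comparison principle holds for Lipschitz viscosity solutions, defined by smooth test functions, of translation invariant Hamilton--Jacobi equations on the Wasserstein space with idiosyncratic and common noise. It holds if and only if the idiosyncratic noise is not zero, or the convex and concave envelopes of the Hamiltonian on every convex body can be computed with at most one interior point. In all other cases uniqueness fails. The sufficiency extends to variable coefficients, and to semicontinuous solutions when the noise vanishes nowhere. The proof attaches labels to the mass and shows that they can be removed again.
\end{abstract}

\section{Introduction}

This paper characterizes the validity of the comparison principle for
\begin{align}\label{eq:model}
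-\pa_t u+\int\Big(H(D_\mu u(x))-\tfrac12\Tr\big(\sigma\sigma^\top D_{x\mu}u(x)\big)\Big)\mu(dx)-G(\Hc u)=0
\end{align}
on $(0,T)\times\Pc_2(\R^d)$. The Hamiltonian $H$ is any locally Lipschitz function, and the matrix $\sigma$ is the idiosyncratic volatility. The common noise enters through a nondecreasing Lipschitz function $G$ of the partial Hessian $\Hc u$, which is the second derivative of $u$ along translations of $\mu$. Viscosity solutions are understood in the standard sense, with smooth test functions. For solutions that are Lipschitz in $W_1$, Theorem~\ref{thm:iff} states that
\[
\text{comparison}\iff\text{uniqueness}\iff \sigma\neq0\ \text{ or }\ H\text{ is single-phase}.
\]
The single-phase condition is Definition~\ref{def:phase}. In dimension one it says that the graph of $H$ has no double tangent. Thus noise of rank one is enough for every $H$. Without idiosyncratic noise, uniqueness holds for $p^3$ and for $|p_1|-|p_2|$, it fails for $p^4-p^2$, and among superlinear Hamiltonians it holds only for the convex ones. The common noise plays no role in the criterion. Theorem~\ref{thm:comp} extends the sufficiency to coefficients that depend on $(x,\mu)$.

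Such equations describe mean field control when $H$ is convex, and zero-sum games of mean field type \cite{CP} when it is not. Bayraktar, Ekren and Zhang \cite{BEZ} proved comparison for equations with a partial Hessian, assuming that one semisolution is Lipschitz in a weak Fourier metric. Daudin, Jackson and Seeger \cite{DJS} removed this assumption for nonconvex $H$ on the torus. Their proof needs nondegenerate idiosyncratic noise, and they single out degenerate noise as a case requiring new ideas. Other approaches enlarge the class of test functions, by lifting to $L^2$, by allowing plans as derivatives, or by adding an entropy \cite{GT,Ber,DS,BL}. The relation between the standard notion and the enlarged ones is described as unclear in \cite{BEZ,BL}. For first-order equations of the form \eqref{eq:model}, Proposition~\ref{prop:lift} says exactly when the standard and the lifted notions agree.

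We now describe the difficulty and the method. A smooth test function assigns one momentum $D_\mu\varphi(x)$ to each position $x$. Doubling of variables with $W_2^2$ produces a distribution of momenta at each position, and a nonlinear $H$ sees the difference. We therefore test $u$ with functions of \emph{labelled} measures, for which the momentum depends on a position and a label. For these test functions comparison always holds. It remains to show that a standard subsolution satisfies the labelled inequality. Away from atoms, the labels can be rearranged into a function of the position. Any nonzero idiosyncratic noise excludes large atoms. Without it, we perturb the test function so that an atom either splits, which increases a bounded quantity, or admits momenta in a larger convex set. The single-phase condition lets this set grow at no cost, until it contradicts the Lipschitz bound. When the condition fails, a spurious subsolution can be written down.

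Let us mention further related work and the origin of our tools. Comparison results that use the control representation are in \cite{CGKPR,BCEQTZ}. Extensions of \cite{BEZ} to semicontinuous solutions and to state-dependent common noise, under structure conditions in the Fourier metric, are in \cite{BEHZ,BEHZ2}. Notions of solution based on subdifferentials are compared in \cite{GT,Jim}. Separating the mean from the centered measure, so that the finite dimensional Ishii lemma applies, is the idea of \cite{BEZ}. Fourier and moment penalizations come from Soner and Yan \cite{SY1,SY2}. That noise keeps maximum points away from singular measures is exploited in \cite{DS,BL}. Lemma~\ref{lem:pure} is the purification argument of Dvoretzky, Wald and Wolfowitz \cite{DWW}. Lemma~\ref{lem:fourier} is modelled on the bound of $W_2^2$ by the Zolotarev distance \cite{Rio,BB}.

The paper is organized as follows. Section 2 introduces the derivatives and the single-phase condition. Section 3 states the main results, and Section 4 gives examples. Section 5 contains auxiliary lemmas. Theorems~\ref{thm:label} and~\ref{thm:comp} are proved in Sections 6 and 7. Section 8 proves Theorem~\ref{thm:iff} and the statements of Section 4.

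\medskip
\noindent{\bf Notation.} We write $\bar\mu$ for the mean of $\mu$, $\mu^\circ$ for its centered translate, and $\langle f,\mu\rangle=\int f\,d\mu$. We set $W_q^q(\mu,\nu)=\inf\E|X-Y|^q$, the infimum being over couplings, and $\Var Y=\E|Y-\E Y|^2$. The closed ball of radius $R$ centered at $0$ is $B_R$. A convex body is a compact convex subset of $\R^d$ with nonempty interior. For matrices, $|\cdot|$ is the Frobenius norm and $\|\cdot\|$ the operator norm. Probability spaces are enlarged whenever a coupling requires it.

\section{Derivatives and envelopes}

\subsection{Derivatives on the space of measures}
As in \cite{CD}, $D_\mu\varphi$ and $D_{x\mu}\varphi$ are the gradient and the Hessian in $x$ of the linear derivative $\frac{\delta\varphi}{\delta\mu}(x)$. The lift of $u$ is $U(t,X)=u(t,\mathrm{Law}(X))$, $X\in L^2$. The partial Hessian is
\[
\Hc\varphi(t,\mu)=D_h^2\,\varphi\big(t,(I_d+h)_\sharp\mu\big)\big|_{h=0}=\int D_{x\mu}\varphi\,d\mu+\iint D^2_{\mu\mu}\varphi\,d\mu\,d\mu.
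\]
A \emph{test function} is a function $\varphi$ with a $C^1$ lift such that $\pa_t\varphi$, $D_\mu\varphi$, $D_{x\mu}\varphi$ and $D^2_{\mu\mu}\varphi$ exist and are continuous. Locally uniformly in $(t,\mu)$, we require $D_\mu\varphi$ to grow at most linearly and the second derivatives at most quadratically.

\subsection{The single-phase condition}
For a convex body $K$ and $q\in K$, let $\Mc(K,q)$ be the set of probability measures on $K$ with mean $q$. Let $\Mc_1(K,q)$ consist of those whose restriction to the interior of $K$ is a multiple, possibly zero, of a Dirac mass. Both sets are compact.

\begin{definition}\label{def:phase}
A continuous function $h$ is \emph{upper single-phase on $K$} if
\begin{align}\label{eq:phase}
\max_{\nu\in\Mc(K,q)}\langle h,\nu\rangle=\max_{\nu\in\Mc_1(K,q)}\langle h,\nu\rangle\qquad\text{for all }q\in K.
\end{align}
It is \emph{single-phase on $K$} if both $h$ and $-h$ have this property. It is \emph{single-phase} if this holds for every convex body.
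\end{definition}

The left side of \eqref{eq:phase} is the concave envelope of $h$ on $K$. So the condition says that the envelope never needs two interior points. It is preserved under uniform limits. It is automatic for $q\in\pa K$, since then every $\nu\in\Mc(K,q)$ is carried by $\pa K$.

\section{Notion of viscosity solutions and main results}

\subsection{Viscosity solutions}
We consider the equation $\Fc[u]=0$, where
\begin{align}\label{eq:pde}
\Fc[u]:=-\pa_t u+\int\Big(H(x,\mu,D_\mu u)-\tfrac12\Tr\big(\sigma\sigma^\top(x,\mu)D_{x\mu}u\big)\Big)\mu(dx)-G(\Hc u).
\end{align}

\begin{assumption}\label{ass}
There is a constant $\Lambda$ with the following properties, where $\varrho=|x-x'|+W_1(\mu,\mu')$.
\begin{itemize}
\item[(i)] $|H(x,\mu,0)|\le\Lambda$ and $|H(x,\mu,p)-H(x',\mu',p')|\le\Lambda|p-p'|+\Lambda(1+|p|)\varrho$.
\item[(ii)] $|\sigma|\le\Lambda$ and $|\sigma(x,\mu)-\sigma(x',\mu')|\le\Lambda\varrho$.
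\item[(iii)] $G$ is nondecreasing and $\Lambda$-Lipschitz on symmetric matrices.
\end{itemize}
\end{assumption}

\begin{definition}
Let $u:[0,T]\times\Pc_2(\R^d)\to\R$ be upper semicontinuous for $W_1$, with $u\le C(1+\int|x|\,d\mu)$. It is a \emph{subsolution} if $\Fc[\varphi](t,\mu)\le0$ whenever $\varphi$ is a test function, $0<t<T$, and $u-\varphi$ has a $W_2$-local maximum at $(t,\mu)$. Supersolutions are defined symmetrically, and a solution is both. We call $u$ \emph{$L$-Lipschitz} if it is continuous and $|u(t,\mu)-u(t,\nu)|\le LW_1(\mu,\nu)$.
\end{definition}

\subsection{Labelled test functions}
Let $\Zc$ be a finite set of labels and $m\in\Pc_2(\R^d\times\Zc)$. Write $m(dx,z)=\pi_z(x)\mu(dx)$, and let $(X,Z)$ have law $m$. We use $u(t,m)$ to mean $u(t,\mu)$. A \emph{labelled test function} has the form
\[
\Phi(t,m)=F\big(t,\langle f,m\rangle\big)+\iint k(x-x')\,\mu(dx)\mu(dx')+\eta(t)\int|x|^2\mu(dx).
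\]
Here $f(x,z)$ has finitely many components, $k$ is even, $\eta>0$, and all four functions are smooth. The derivatives of $f$ and $k$ of every order $\ge1$ are bounded. Put
\[
c_z(x)=\frac{\delta\Phi}{\delta m}(t,m)(x,z),\qquad P=\nabla c_Z(X),\qquad N=D^2c_Z(X),
\]
and let $\Hc\Phi$ be the second derivative of $\Phi$ along translations in $x$. Define
\[
\Fc[\Phi](t,m)=-\pa_t\Phi+\E\Big[H(X,\mu,P)-\tfrac12\Tr\big(\sigma\sigma^\top(X,\mu)N\big)\Big]-G(\Hc\Phi).
\]
A point $(t,m)$ with $0<t<T$ is a \emph{contact} of $u$ with $\Phi$ if, for some $r>0$, it maximizes $u-\Phi$ among the points of
\[
\Nc=\{(t',m'):|t'-t|+|\langle f,m'-m\rangle|\le r\}
\]
for which $m'$ has the same label marginal as $m$. The main technical result is the following.

\begin{thm}\label{thm:label}
Let Assumption~\ref{ass} hold and let $u$ be a subsolution. Suppose that one of the following holds.
\begin{itemize}
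\item[(A)] $\sigma(x,\mu)\ne0$ for all $(x,\mu)$.
\item[(B)] $\sigma\equiv0$, $u$ is $L$-Lipschitz, and every $H(x,\mu,\cdot)$ is upper single-phase on every convex body contained in $B_{L+1}$.
\end{itemize}
Then $\Fc[\Phi]\le0$ at every contact of $u$ with a labelled test function $\Phi$.
\end{thm}

\subsection{Comparison of viscosity solutions}

\begin{thm}\label{thm:comp}
Let Assumption~\ref{ass} hold. Let $u$ be a subsolution and $v$ a supersolution with $u(T,\cdot)\le v(T,\cdot)$. Then $u\le v$ on $(0,T]\times\Pc_2(\R^d)$ in each of the following cases.
\begin{itemize}
\item[(A)] $\sigma(x,\mu)\neq0$ for all $(x,\mu)$.
\item[(B)] $\sigma\equiv0$, $u$ and $v$ are $L$-Lipschitz, and every $H(x,\mu,\cdot)$ is single-phase on every convex body contained in $B_{L+1}$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:iff}
Let $H:\R^d\to\R$ be locally Lipschitz, $\sigma$ a constant matrix, and $G$ nondecreasing and Lipschitz. For equation \eqref{eq:model} the following are equivalent.
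\begin{itemize}
\item[(a)] If $u$ is a Lipschitz subsolution, $v$ is a Lipschitz supersolution and $u(T,\cdot)\le v(T,\cdot)$, then $u\le v$.
\item[(b)] Two Lipschitz solutions with the same terminal values coincide.
\item[(c)] Either $\sigma\ne0$, or $H$ is single-phase.
\end{itemize}
\end{thm}

\begin{rmk}
(i) The two solutions constructed when (c) fails remain solutions for any larger class of test functions with differentiable lifts and a partial Hessian.

(ii) We do not treat controlled idiosyncratic volatility, state-dependent common noise, or a coefficient $\sigma$ that vanishes on only part of the space. Necessity is proved for constant coefficients.
\end{rmk}

\section{Application to nonconvex Hamiltonians}

The criterion is easy to check in many cases. The proofs are in Section~\ref{s:last}.

\begin{proposition}\label{prop:ex}
Let $H:\R^d\to\R$ be continuous.
\begin{itemize}
\item[(i)] $H$ is single-phase if it is convex, or concave, or harmonic, or $C^1$ with injective gradient. The same holds if $H$ is convex along all lines in one direction and concave along all lines in some direction.
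\item[(ii)] Let $d=1$. Then $H$ fails to be single-phase if and only if it has a double tangent, in the following sense. For $h=H$ or $h=-H$ there are an affine function $\ell$ and points $p_0<p_1<p_2<p_3<p_4$ such that $h\le\ell$ on $[p_0,p_4]$, with equality at $p_1,p_3$ and strict inequality at $p_0,p_2,p_4$.
\item[(iii)] If $H(p)/|p|\to\infty$ as $|p|\to\infty$, then $H$ is single-phase if and only if it is convex.
\end{itemize}
\end{proposition}

For instance, if two players steer different coordinates, then $H(p)=H_1(p_1)-H_2(p_2)$ with $H_1,H_2$ convex. Comparison then holds for every constant $\sigma$, including $\sigma=0$. The criterion is sensitive to the dimension: $p_1^4-p_1^2$ is single-phase on $\R^2$ but not on $\R$.

\begin{proposition}\label{prop:lift}
Let $\sigma=0$ and $G=0$ in \eqref{eq:model}. The lift of every Lipschitz solution is a Crandall--Lions solution of $-\pa_tU+\E H(DU)=0$ on $L^2$ if and only if $H$ is single-phase.
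\end{proposition}

\section{Auxiliary results}

\subsection{Contacts}
In this subsection $u$ is any subsolution and Assumption~\ref{ass} holds. Set
\[
\Delta(t,m)=\E\big|P-\E[P\,|\,X]\big|^2=\inf_{b\in C_b}\E|P-b(X)|^2.
\]
We first record two facts about a contact $(t,m)$, taking $r$ small.

\emph{Compactness.} The superlevel sets of $u-\Phi$ in $\Nc$ have bounded second moments and are $W_1$-compact. Suppose that a sequence converges in $W_1$ and that the values of $u-\Phi$ converge to the value at the limit. Since $u$ is upper semicontinuous and the second moment is lower semicontinuous, the second moments converge. Hence the law of $(X,P,N)$ converges in $W_2$. It follows that $\Fc[\Phi]$ converges, and that the upper limit of $\Delta$ is at most its value at the limit.

\emph{Localization.} Add $(t'-t)^4+\sum_{j\le J}\langle g_j,m'-m\rangle^4$ to $\Phi$, where $(g_j)$ is a measure-determining sequence of smooth functions with bounded derivatives that begins with the components of $f$. The new maximizers are the old ones at which the added terms vanish. They are interior to $\Nc$, and $\Fc$ and $\Delta$ are unchanged there. They converge to $(t,m)$ as $J\to\infty$. So, to prove $\Fc[\Phi]\le\Lambda\sqrt\Delta$ or $\Fc[\Phi]\le0$ at every contact, we may assume that all maximizers are interior, and it suffices to prove the inequality at one of them.

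\begin{lemma}\label{lem:soft}
At every contact, $\Fc[\Phi]\le\Lambda\sqrt\Delta$.
\end{lemma}
\begin{proof}
Let $w(m')$ be the vector of label masses, and let $\Ent(m')=\int\sum_z\pi'_z\log\pi'_z\,d\mu'$. The entropy is bounded and lower semicontinuous. Let $(t_\e,m_\e)$ maximize
\[
u-\Phi_\e-\e\Ent,\qquad \Phi_\e(t',m')=\Phi(t',m')+\e^{-1}|w(m')-w(m)|^2,
\]
over all of $\Nc$. Along a subsequence, these points and their values converge to a maximizer of the original problem. The penalty adds only constants to the functions $c_z$, so it does not change $\Fc$ or $\Delta$.

Let $c_z$ be the linear derivative of $\Phi_\e$ at $(t_\e,m_\e)$. Varying the labels while keeping $\mu_\e$ fixed gives
\[
\pi_z(x)=e^{-c_z(x)/\e}\Big/\sum_{z'}e^{-c_{z'}(x)/\e}\qquad\mu_\e\text{-a.e.}
\]
Use this formula to define $\pi_z$ on $\R^d$. Its derivatives are bounded, because those of $c_z-c_{z'}$ are. Set
\[
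m[\mu](dx,z)=\pi_z(x-\bar\mu+\bar\mu_\e)\,\mu(dx),\qquad\varphi(t,\mu)=(\Phi_\e+\e\Ent)(t,m[\mu]).
\]
Then $\varphi$ is a test function, and $u-\varphi$ has a local maximum at $(t_\e,\mu_\e)$.

The map $\mu\mapsto m[\mu]$ commutes with translations, so $\Hc\varphi=\Hc\Phi$ at this point. Since $c_z+\e\log\pi_z$ does not depend on $z$ and $\sum_z\nabla\pi_z=0$, the dependence of $\pi_z$ on $\bar\mu$ contributes nothing to the first derivative. Thus $\frac{\delta\varphi}{\delta\mu}=-\e\log\sum_ze^{-c_z/\e}$ up to a constant, and
\[
D_\mu\varphi=\sum_z\pi_z\nabla c_z,\qquad D_{x\mu}\varphi\le\sum_z\pi_zD^2c_z.
\]
So $\Fc[\Phi]\le\Fc[\varphi]+\Lambda\sqrt\Delta\le\Lambda\sqrt\Delta$ at $(t_\e,m_\e)$. Let $\e\to0$.
\end{proof}

\begin{lemma}\label{lem:pure}
Let $(t,m)$ be a contact and $B\subset\R^d$ a Borel set. By changing $\pi$ on $B$ only, one obtains a contact with the same $c_z$, $\Fc[\Phi]$ and $\E|P|^2$, for which $Z$ is a function of $X$ on $B$ outside at most $n_0$ atoms of $\mu$. The number $n_0$ depends only on $d$, $|\Zc|$ and the number of components of $f$.
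\end{lemma}
\begin{proof}
It suffices to preserve the integrals of the following $n_0$ functions of $(x,z)$: the indicators of the labels, the entries of $f$, $\nabla f$ and $D^2f$, and
\[
H(x,\mu,\nabla c_z),\qquad\Tr(\sigma\sigma^\top D^2c_z),\qquad|\nabla c_z|^2.
\]
The admissible $\pi$ form a weak-$*$ compact convex subset of $L^\infty(\mu)$. Take an extreme point. If it fails the conclusion, there are $n_0+1$ disjoint subsets of $B$ of positive measure, on each of which some two labels have weights bounded away from zero. A nontrivial linear combination of the corresponding exchanges of labels preserves the $n_0$ integrals. It can be applied with either sign, which contradicts extremality.
\end{proof}

\subsection{Sorting momenta}
Let $\nu$ be a compactly supported measure that is not a Dirac mass. Define its span and its thickness by
\[
V(\nu)=\operatorname{span}(\operatorname{supp}\nu-\bar\nu),\qquad\vartheta(\nu)=\min_{e\in V(\nu),\,|e|=1}\int|e\cdot(p-\bar\nu)|\,\nu(dp)>0.
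\]

\begin{lemma}\label{lem:sort}
Let $\nu$ be centered and supported in $B_R$, with $\vartheta(\nu)\ge\vartheta>0$. Let $\rho\in\Pc_2(\R^d)$ and $\theta=1-\max_y\rho(\{y\})$. Among the couplings $(Y,P)$ of $\rho$ and $\nu$ that minimize $\E[P\cdot Y]$, there is one with
\[
\E\big|\E[P\,|\,Y]\big|^2\ge\alpha^3\theta,\qquad\alpha=\frac{\vartheta}{2R+12}.
\]
\end{lemma}
\begin{proof}
Let $\Pi$ be the orthogonal projection on $V=V(\nu)$. Fix a unit vector $e\in V$ and a Borel injection $\xi:\R^d\to[0,1]$. Take an optimal coupling. If a fiber of $\Pi$ has $\rho$-measure greater than $1/2$, rearrange the coupling on that fiber so that $\xi(Y)$ and $P\cdot e$ are oppositely ordered. This does not change the cost.

Let $b(y)=\E[P\,|\,Y=y]$ and $O=\{|b|\le\alpha\}$. It suffices to show that $\rho(O^c)\ge\min(\alpha,\theta)$. Suppose not. Then $\rho(O)>1-\alpha>1/2$, and $\rho|_O$ is not concentrated at one point. Condition on $Y\in O$, and let primes denote independent copies. Put $W=\Pi Y$ if this variable is not a.s.\ constant, and $W=\xi(Y)e$ otherwise. In both cases $W$ takes values in $V$ and is not constant. By optimality, or by the rearrangement, $(P-P')\cdot(W-W')\le0$ a.s.

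Averaging over $P'$ given $Y'$ yields $P\cdot(W-W')\le\alpha|W-W'|$. The conditional mean of the left side given $(Y,Y')$ is at least $-\alpha|W-W'|$. Hence $\E|P\cdot(W-W')|\le3\alpha\E|W-W'|$. By the triangle inequality,
\[
(\vartheta-R\alpha)\,\E|W'-W''|\le\E|P\cdot(W'-W'')|\le6\alpha\,\E|W-W'|.
\]
So $\vartheta\le(R+6)\alpha=\vartheta/2$, a contradiction.
\end{proof}

\subsection{A Fourier penalization}
Write $Q_s\psi(x)=\inf_y\{\psi(y)+|x-y|^2/2s\}$ and $Q^s\psi=-Q_s(-\psi)$. We use the Lasry--Lions bounds \cite{LL}: for $0<r<s$,
\begin{align}\label{eq:LL}
Q_s\psi\le Q^rQ_s\psi\le Q_{s-r}\psi,\qquad-\tfrac1rI_d\le D^2Q^rQ_s\psi\le\tfrac1{s-r}I_d.
\end{align}

\begin{lemma}\label{lem:fourier}
For $\e>0$ and $n\ge1$ there is a smooth function $D_n(\rho,\rho')\ge0$ of finitely many Fourier coefficients of two centered measures, with the following properties.
\begin{itemize}
\item[(i)] $D_n(\rho,\rho')\le\frac1\e\int|x|^2\,d(\rho+\rho')+\frac1n$.
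\item[(ii)] Its linear derivatives in $\rho$ and $\rho'$ are trigonometric polynomials $f$ and $-g$ with $\|D^2f\|,\|D^2g\|\le6/\e$. For all constant matrices with $|\sigma|,|\sigma'|\le\Lambda$,
\[
\tfrac12\int\Tr(\sigma\sigma^\top D^2f)\,d\rho-\tfrac12\int\Tr(\sigma'\sigma'^\top D^2g)\,d\rho'\le\frac{|\sigma-\sigma'|^2}\e+\frac1n.
\]
\item[(iii)] If $\psi$ is continuous and $2^n\mathbb Z^d$-periodic, then for all $\mu,\mu'\in\Pc_2(\R^d)$,
\[
\langle Q_\e\psi,\mu\rangle-\langle\psi,\mu'\rangle\le\frac{|\bar\mu-\bar\mu'|^2}{2\e}+D_n(\mu^\circ,\mu'^\circ)+\frac3n.
\]
\end{itemize}
\end{lemma}
\begin{proof}
Choose a Fej\'er kernel of period $2^n$ that approximates within $1/n$ every periodic function with Hessian bounded by $6/\e$. Let $\Omega$ be its set of nonzero frequencies. Consider the pairs $(f,g)$ in which each function is affine plus a trigonometric polynomial with frequencies in $\Omega$, and
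\begin{align}\label{eq:pairs}
\|D^2f\|,\|D^2g\|\le6/\e,\qquad f(x)-g(y)\le|x-y|^2/\e.
\end{align}
For centered measures, $\langle f,\rho\rangle-\langle g,\rho'\rangle$ is an affine function of the Fourier coefficients $(y_\omega,y'_\omega)_{\omega\in\Omega}$ of $\rho$ and $\rho'$. The slopes are bounded uniformly in $(f,g)$, and the constant terms are nonpositive. So the supremum $D$ of these affine functions is nonnegative, convex and Lipschitz on the whole coefficient space. Using the independent coupling in \eqref{eq:pairs} gives (i) for $D$, without the error term.

Convolve $f$ and $g$ with centered Gaussians of covariances $s\sigma\sigma^\top$ and $s\sigma'\sigma'^\top$. This preserves \eqref{eq:pairs}, up to adding $s|\sigma-\sigma'|^2/\e$ to the last bound. Therefore
\[
D\big(e^{-s|\sigma^\top\omega|^2/2}y_\omega,\,e^{-s|\sigma'^\top\omega|^2/2}y'_\omega\big)\le D(y,y')+s|\sigma-\sigma'|^2/\e.
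\]
Differentiate at $s=0$. This gives the inequality in (ii), without the error term, at every point where $D$ is differentiable. The gradient there is a limit of admissible slopes, so it satisfies the Hessian bounds. Let $D_n$ be a mollification of $D$ at a sufficiently small scale. Then $|D_n-D|\le1/n$, and (i) and (ii) hold.

For (iii), put $a=\bar\mu-\bar\mu'$ and $\psi_a(y)=\psi(y+\bar\mu')-a\cdot y/\e$. Expanding the square gives
\[
Q_\e\psi(x+\bar\mu)=\frac{|a|^2}{2\e}+\frac{a\cdot x}\e+Q_\e\psi_a(x).
\]
Let $f=Q^{\e/6}Q_\e\psi_a$ and $g=Q^{\e/6}Q_{\e/3}\psi_a$. Both are periodic plus linear. By \eqref{eq:LL} we have $f\ge Q_\e\psi_a$, $g\le\psi_a$ and $f\le Q_{5\e/6}\psi_a\le Q_{\e/2}g$, and $(f,g)$ satisfies \eqref{eq:pairs}. So do their Fej\'er means. Hence $\langle Q_\e\psi_a,\mu^\circ\rangle-\langle\psi_a,\mu'^\circ\rangle\le D(\mu^\circ,\mu'^\circ)+2/n$, which gives (iii).
\end{proof}

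\section{Proof of the labelled inequality}

By Lemmas~\ref{lem:soft} and~\ref{lem:pure}, only atoms can obstruct Theorem~\ref{thm:label}. In case (A) we make the atoms small. In case (B) we study the atoms that are nearly extremal for the violation of the inequality, and show that their momenta can be spread indefinitely.

\subsection{Nonzero idiosyncratic noise}
\begin{proof}[Proof of Theorem~\ref{thm:label} in case (A)]
After localization, let $(t_\tau,m_\tau)$ maximize $u-\Phi_\tau$ in $\Nc$, with the given label marginal, where
\[
\Phi_\tau=\Phi-\sqrt\tau\iint\sqrt{|x-x'|^2+\tau^2}\,\mu(dx)\mu(dx').
\]
As $\tau\to0$ along a subsequence, these points and their values converge to a maximizer of $u-\Phi$. In particular they are contacts for small $\tau$.

The added kernel is concave and $\sqrt\tau$-Lipschitz, with Hessian $-\tau^{-1/2}I_d$ at the origin. It does not affect $\pa_t$ or $\Hc$. So, at $(t_\tau,m_\tau)$,
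\begin{align}\label{eq:atoms}
\Fc[\Phi_\tau]\ge\Fc[\Phi]-2\Lambda\sqrt\tau+\tau^{-1/2}\sum_x\mu_\tau(\{x\})^2|\sigma(x,\mu_\tau)|^2.
\end{align}
The differences $\nabla c_z-\nabla c_{z'}$ are bounded uniformly in $\tau$, so the left side is bounded above by Lemma~\ref{lem:soft}. The measures $\mu_\tau$ stay in a compact set, and $\sigma$ is continuous and never zero. Hence $\max_x\mu_\tau(\{x\})\to0$.

Now apply Lemma~\ref{lem:pure} with $B=\R^d$. The new contact has $\Delta\le Cn_0\max_x\mu_\tau(\{x\})$ and the same value of $\Fc[\Phi_\tau]$. By Lemma~\ref{lem:soft}, $\limsup\Fc[\Phi_\tau]\le0$. Then \eqref{eq:atoms} gives $\Fc[\Phi]\le0$ at the limit point.
\end{proof}

\subsection{Jets}
From now on we are in case (B). A \emph{jet} $j$ consists of $t\in(0,T)$, a number $a$, a symmetric matrix $M$, and the law of a square integrable pair $(X,P)$, such that for some $C,r>0$,
\begin{align}\label{eq:jet}
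U(t+s,X+Y)\le U(t,X)+as+\E[P\cdot Y]+\tfrac12M\E Y\cdot\E Y+C(s^2+\Var Y).
\end{align}
This is required for every square integrable $Y$, coupled with $(X,P)$ in any way, and every $s$, provided $|s|+|\E Y|\le r$. Taking $Y$ to be a small negative multiple of $1_{\{|P|>L\}}P/|P|$ shows that $|P|\le L$ a.s. With $\mu$ the law of $X$, set
\begin{align*}
\Fc(j)&=-a+\E H(X,\mu,P)-G(M),\\
I(j)&=\E\big|\E[P\,|\,X]\big|^2=\sup_b\E\big[2P\cdot b(X)-|b(X)|^2\big].
\end{align*}
The supremum can be taken over bounded Borel functions or over bounded continuous ones. In particular $I$ is lower semicontinuous.

\begin{lemma}\label{lem:jets}
Let $\e>0$.
\begin{itemize}
\item[(i)] A contact defines a jet with $a=\pa_t\Phi$, $M=\Hc\Phi+\e I_d$ and the same $(X,P)$.
\item[(ii)] For each jet there are contacts with $\Hc\Phi=M+\e I_d$ whose time, time derivative and law of $(X,P)$ converge to those of the jet, the last in $W_2$.
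\item[(iii)] A jet remains a jet if $P$ is replaced by its conditional expectation given a $\sigma$-field for which $X$ is measurable.
\item[(iv)] Every jet satisfies $\Fc(j)\le\Lambda\big(\E|P-\E[P\,|\,X]|^2\big)^{1/2}$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The lift of $\Phi$ has a locally Lipschitz gradient and is twice continuously differentiable along translations. Expand it first in $\E Y$ and then in $(s,Y-\E Y)$, and use Young's inequality on the cross terms. This gives \eqref{eq:jet} when $\Var Y$ is small. For the remaining $Y$, increase $C$ and use the Lipschitz bound on $u$.

(ii) Replace $M$ by $M+\e I_d$ and $C$ by $C'=C+1$. As a function of $s$ and $X_1=X+Y$, the right side of \eqref{eq:jet} becomes
\[
\E[\zeta\cdot X_1]+C'\E|X_1|^2+q(s,\E X_1),\qquad\zeta=P-2C'(X-\E X),
\]
where $q$ is a quadratic polynomial. Replace $\zeta$ by finitely valued functions $\zeta_n$ of $(X,P)$ that converge to $\zeta$ in $L^2$. This defines a labelled test function with label $\zeta_n$. Maximize $u$ minus this function over $|s|+|\E Y|\le r$, and glue the maximizer to $(X,P)$ along $\zeta_n$. By \eqref{eq:jet},
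\[
\tfrac\e2|\E Y|^2+s^2+\Var Y\le\|\zeta_n-\zeta\|_{L^2}\|Y\|_{L^2}.
\]
So $(s,Y)\to0$. The maximizers are therefore contacts for large $n$, and their momenta converge to $P$ in $L^2$.

(iii) Let $\tilde P$ be the conditional expectation, so that $\E[P\,|\,X,\tilde P]=\tilde P$. Given $(X,\tilde P,Y)$, realize $P$ conditionally independent of $Y$ given $(X,\tilde P)$. Then $\E[P\cdot Y]=\E[\tilde P\cdot Y]$.

(iv) This follows from (ii), Lemma~\ref{lem:soft} and the upper semicontinuity of $\Delta$.
\end{proof}

\subsection{Zero idiosyncratic noise}
\begin{proof}[Proof of Theorem~\ref{thm:label} in case (B)]
By Lemma~\ref{lem:jets}(i), it suffices to show that $\Fc(j)\le0$ for all jets. Suppose that some jet has $\Fc(j)=3\gamma>0$. Set
\[
\lambda=\gamma/L^2,\qquad J=\Fc+\lambda I,\qquad J^*=\sup_jJ(j).
\]
By Lemma~\ref{lem:jets}(iv), $3\gamma\le J^*<\infty$.

Let $\mathfrak H$ be the closure in $C(B_{L+1})$ of the functions $H(x,\mu,\cdot)$. It is compact, and its elements are upper single-phase on the convex bodies in $B_{L+1}$. The \emph{type} of an atom $x$ of a jet is the pair
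\[
(h_x,\nu_x)=\big(H(x,\mu,\cdot),\ \mathrm{Law}(P\,|\,X=x)\big)
\]
in the compact space $\mathfrak H\times\Pc(B_L)$. Put $\gap(h,\nu)=\langle h,\nu\rangle-h(\bar\nu)$. Call $(h,\nu)$ \emph{critical} if there are jets $j_n$ and nonempty finite sets $\Ac_n$ of their atoms such that
\[
J^*-J(j_n)=o\big(\mu_n(\Ac_n)\big),\qquad(h_x,\nu_x)\to(h,\nu)\ \text{ uniformly in }x\in\Ac_n.
\]

\medskip
\noindent{\it Step 1: There is a critical pair with positive gap.}
By Lemma~\ref{lem:jets}(i),(ii) and the lower semicontinuity of $I$, there are jets $j_n$ coming from contacts with $J(j_n)\to J^*$. Apply Lemma~\ref{lem:pure} with $B$ the complement of the set of atoms. This does not change $\Fc$ and does not decrease $I$. So we may assume that $P$ is a function of $X$ outside the atoms. Averaging $P$ on the atoms and using Lemma~\ref{lem:jets}(iii),(iv), we get
\[
2\gamma-o(1)\le\Fc(j_n)\le\sum_x\mu_n(\{x\})\gap(h_x,\nu_x).
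\]
Gaps are at most $2\Lambda L$. Hence the atoms with gap at least $\gamma$ have total mass bounded away from zero. Along a subsequence, the distributions of their types, weighted by mass, converge to a nonzero measure. By a diagonal argument, any point of its support is critical, and it has gap at least $\gamma$.

\medskip
\noindent{\it Step 2: Critical atoms cannot be split.}
Fix $\vartheta>0$ and a critical pair $(h,\nu)$ with $\vartheta(\nu)>\vartheta$. Let $c=(\vartheta/(4L+12))^3$ and $C_0=4\Lambda+24\lambda L$, and set
\[
\delta=\min\{1,\ \lambda c/(2C_0)\}.
\]
This number depends on $\nu$ only through $\vartheta$. In this step and the next we drop the index $n$. The symbol $o(\cdot)$ refers to $n\to\infty$ and is uniform in $x\in\Ac$. Write $w=\mu(\Ac)$.

Let $\Pi^\perp$ be the orthogonal projection on $V(\nu)^\perp$. Choose $\beta\to0$ so slowly that the events
\[
E_x=\{X=x,\ |\Pi^\perp(P-\bar\nu)|\le\beta\},\qquad x\in\Ac,
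\]
have probability $w_x=(1-o(1))\mu(\{x\})$. Write $\E_x$ for conditional expectation given $E_x$, and use primes for independent copies under it. Set $\hat P=P-\Pi^\perp(P-\E_xP)$ on $E_x$, and $\hat P=P$ elsewhere. Then $|\hat P-P|\le2\beta$. For large $n$, the law of $\hat P-\E_xP$ on $E_x$ is centered, is supported in $B_{2L}$, spans $V(\nu)$, and has thickness at least $\vartheta$.

For $\tau>0$ let
\[
k_\tau(y)=2\sqrt{|y|^2+\tau^2}-2\tau-|y|.
\]
This function is even and $1$-Lipschitz, $k_\tau(0)=0$, and $k_\tau(y)\ge|y|-2\tau$. Moreover $k_\tau(y)-|y|^2/\tau$ is concave, and every vector of $B_1$ is a supergradient at $0$. Given $\e>0$, maximize
\begin{multline}\label{eq:pert}
U(t+s,X+Y)-as-\E[\hat P\cdot Y]-\tfrac12(M+\e I_d)\E Y\cdot\E Y\\
-(C+1)(s^2+\Var Y)-\delta\sum_{x\in\Ac}w_x\E_xk_\tau(Y-Y')
\end{multline}
over $|s|+|\E Y|\le r$ and over all couplings of $Y$ with $(X,P)$. A maximizer exists by $W_1$-compactness. Since $\E_x(P-\hat P)=0$, for $2\beta\le\delta$ we have
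\[
\E[(P-\hat P)\cdot Y]\le\delta\sum_xw_x\E_x|Y-Y'|.
\]
Comparing with $(s,Y)=(0,0)$ and using \eqref{eq:jet}, we find that a maximizer satisfies
\[
\tfrac\e2|\E Y|^2+s^2+\Var Y\le2\delta\tau.
\]
For each $n$ we take $\e$, and then $\tau$, so small that all errors caused by $\e$ and by the size of $(s,Y)$ are $o(\min_xw_x)$.

Given the law of $Y$ on $E_x$, the expression \eqref{eq:pert} depends on the coupling on $E_x$ only through $\E_x[\hat P\cdot Y]$. Let $1-\theta_x$ be the mass of the largest atom of this law, and put $b_x(y)=\E_x[\hat P\,|\,Y=y]$. By Lemma~\ref{lem:sort}, we may choose the maximizer so that
\begin{align}\label{eq:progress}
\E_x|b_x(Y)|^2\ge|\E_xP|^2+c\,\theta_x,\qquad x\in\Ac.
\end{align}

On each $E_x\times E_x$, let $\xi(\omega,\omega')$ be an antisymmetric choice of supergradient of $k_\tau$ at $Y(\omega)-Y(\omega')$. Put $S(\omega)=2\delta\,\E_x\xi(\omega,\cdot)$ on $E_x$, and $S=0$ elsewhere. If $Y$ is replaced by $Y+Y_1$, the quantity $\delta\sum_xw_x\E_xk_\tau(Y-Y')$ increases by at most $\E[S\cdot Y_1]+2\delta\tau^{-1}\Var Y_1$. So maximality gives a jet $j^\sharp$ at $(t+s,X+Y)$, with time derivative $a+2(C+1)s$, matrix $M+\e I_d$, and momentum
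\begin{align}\label{eq:newP}
P^\sharp=\hat P+S+(M+\e I_d)\E Y+2(C+1)(Y-\E Y).
\end{align}
For now take $\xi=0$ on $\{Y=Y'\}$. Then $\E_x|S|\le4\delta\theta_x$, and therefore
\[
\Fc(j^\sharp)\ge\Fc(j)-4\Lambda\delta\sum_xw_x\theta_x-o(w).
\]

To estimate $I(j^\sharp)$, use its variational formula with the following $b$. In a very small ball around each $x\in\Ac$, let $b=b_x(\cdot-x)$, where $b_x$ is extended so that $|b_x|\le3L$. Outside these balls, let $b$ be a bounded continuous function that is nearly optimal for $I(j)$. For fixed $n$, the event $\{X\notin\Ac\}$ then contributes at least as much as it does to $I(j)$, up to an arbitrarily small error. The events $\{X=x\}\setminus E_x$ have total probability $o(w)$. On $E_x$ we use \eqref{eq:progress} and \eqref{eq:newP}. This gives
\[
I(j^\sharp)\ge I(j)+(c-24L\delta)\sum_xw_x\theta_x-o(w).
\]
By the choice of $\delta$,
\[
J^*\ge J(j^\sharp)\ge J^*+\tfrac12\lambda c\sum_xw_x\theta_x-o(w).
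\]
Consequently $\sum_xw_x\theta_x=o(w)$ and $J(j^\sharp)=J^*-o(w)$.

\medskip
\noindent{\it Step 3: The momenta of a critical atom can be moved.}
Let $\tilde\nu$ have the same mean as $\nu$. Suppose that there is a coupling $(P_0,\tilde P)$ of $\nu$ and $\tilde\nu$ with
\begin{align}\label{eq:move}
|Q|\le\delta/2,\qquad Q:=\tilde P-\E[P_0\,|\,\tilde P].
\end{align}
We claim that
\begin{align}\label{eq:claim}
\langle h,\tilde\nu\rangle\ge\langle h,\nu\rangle\quad\Longrightarrow\quad\langle h,\tilde\nu\rangle=\langle h,\nu\rangle\ \text{ and $(h,\tilde\nu)$ is critical.}
\end{align}

By Step 2, after discarding from $\Ac$ atoms of total mass $o(w)$, we have $\theta_x=o(1)$. Let $y_x$ be the largest atom of $Y$ on $E_x$, and let $E_x^*=E_x\cap\{Y=y_x\}$. For $\tau$ small, the points $x+y_x$ are distinct atoms of $j^\sharp$, and $\{X+Y=x+y_x\}$ differs from $E_x^*$ by an event of probability $o(w_x)$. The function $H$ at these atoms converges to $h$, and the law of $P^\sharp$ on $E_x^*$ converges to $\nu$. So we can realize $(P_0,\tilde P)$ on each $E_x^*$ with $\E\big[|P_0-P^\sharp|\,\big|\,E_x^*\big]=o(1)$.

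Now change the supergradient on $E_x^*\times E_x^*$ to
\[
\xi=\frac{Q-Q'}{2\delta(1-\theta_x)}\in B_1.
\]
Since $Q$ has mean zero, this adds $Q$ to the momentum \eqref{eq:newP} on $E_x^*$. Next, by Lemma~\ref{lem:jets}(iii), replace the momentum on each $E_x^*$ by its conditional expectation given $\tilde P$. In the resulting jet $\tilde j$, the momentum on $E_x^*$ is
\[
\tilde P+\E[P^\sharp-P_0\,|\,\tilde P,E_x^*],
\]
which is within $o(1)$ of $\tilde P$ in conditional mean. Neither operation changes the conditional mean of the momentum given $X+Y$. Hence $I(\tilde j)=I(j^\sharp)$, and
\[
J^*\ge J(\tilde j)=J^*+w\big(\langle h,\tilde\nu\rangle-\langle h,\nu\rangle+o(1)\big).
\]
This proves the equality in \eqref{eq:claim}. The jets $\tilde j$, with the atoms $x+y_x$, then show that $(h,\tilde\nu)$ is critical.

\medskip
\noindent{\it Step 4: Using the single-phase condition.}
Suppose in addition that $\gap(h,\nu)>0$. Let $K_0$ be the convex hull of $\operatorname{supp}\nu$, and let $K=K_0+B_{\delta/8}\subset B_{L+1}$. By \eqref{eq:phase}, there is $\nu'\in\Mc_1(K,\bar\nu)$ with
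\[
\langle h,\nu'\rangle\ge\langle h,\nu\rangle>h(\bar\nu).
\]
So $\nu'$ is not a Dirac mass, and it must charge $\pa K$. By Carath\'eodory's theorem, applied to its part on $\pa K$, we may assume that $\nu'=\sum_i\omega_i\delta_{q_i}$ has finite support.

We show that $\tilde\nu=(1-\alpha)\nu+\alpha\nu'$ satisfies \eqref{eq:move} for all small $\alpha>0$. Choose bounded probability densities $f_i$ with respect to $\nu$ such that $|\int pf_i\,d\nu-q_i|\le\delta/4$. Let $f=\sum_i\omega_if_i$, and fix $R>1$ with $f\le R$. Construct $(P_0,\tilde P)$ as follows.
\begin{itemize}
\item With probability $\alpha\omega_i$, set $\tilde P=q_i$ and draw $P_0$ from $f_i\nu$.
\item With probability $1-\alpha R$, draw $\tilde P$ from $\nu$ and set $P_0=\tilde P$.
\item With probability $\alpha(R-1)$, draw $\tilde P$ from $\nu$, and independently draw $P_0$ from $(R-f)\nu/(R-1)$.
\end{itemize}
The marginals are $\nu$ and $\tilde\nu$. Conditioning first on $\tilde P$ and on whether the first case occurs, we get $|Q|\le\max\{\delta/4,\,2L\alpha R/(1-\alpha)\}$. This is at most $\delta/2$ for small $\alpha$.

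By \eqref{eq:claim}, $(h,\tilde\nu)$ is critical, with the same gap. The support of $\tilde\nu$ contains that of $\nu$, together with a point at distance $\delta/8$ from $K_0$.

To finish, start from a critical pair with positive gap for which $\dim V(\nu)$ is maximal, and set $\vartheta=\vartheta(\nu)/2$. By maximality $V(\tilde\nu)=V(\nu)$. Hence $\vartheta(\tilde\nu)\ge(1-\alpha)\vartheta(\nu)>\vartheta$ for small $\alpha$, and the construction can be repeated forever with the same $\delta$. Critical measures are supported in $B_L$. So we obtain infinitely many points of $B_L$ at mutual distance at least $\delta/8$, which is impossible.
\end{proof}

\section{Proof of the comparison result}

We double the variables and give both measures the same $2^n$ labels. In Step 1 we show that, at a maximum point, the mass carrying a given label is concentrated near one point. In Step 2 we apply Ishii's lemma to finitely many moments. Step 3 derives the contradiction.

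\begin{proof}[Proof of Theorem~\ref{thm:comp}]
The function $-v$ is a subsolution of the equation with data $-H(x,\mu,-p)$, $\sigma$ and $-G(-M)$. So Theorem~\ref{thm:label} applies to both $u$ and $-v$. For a constant $\Gamma$ fixed in Step 3, let
\[
\eta(t)=\eta_0e^{\Gamma(T-t)},\qquad\chi_0(t,\mu)=\eta(t)\Big(1+\int|x|^2d\mu\Big),\qquad\chi=\chi_0+\frac{\eta_0}t.
\]
If the conclusion fails, we can fix $\eta_0>0$ with $\sup(u-v-2\chi)>0$. Put
\[
\Theta=u(t,\mu)-v(t',\mu')-\chi(t,\mu)-\chi(t',\mu')-\frac{|t-t'|^2}{2\e}.
\]
Its superlevel sets are $W_1$-compact, so $\Theta-W_2^2(\mu,\mu')/2\e$ attains its maximum $S_\e$. By the usual penalization argument \cite[Proposition 3.7]{CIL}, $W_2^2/\e\to0$ at the maximizers as $\e\to0$, and their limit points are diagonal maximizers of $u-v-2\chi$. Hence $t,t'<T$ for small $\e$. Fix such an $\e$, and fix $\kappa\in(0,1)$.

\medskip
\noindent{\it Step 1: Doubling of variables with labels.}
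Consider labelled measures $m,m'$ with $2^n$ labels, each of mass $2^{-n}$. Let $m_i,m_i'$ be the conditional laws of the position, and put $a_i=\bar m_i-\bar m_i'$. Define
\[
\Psi_n=2^{-n}\sum_i\Big(\frac{|a_i|^2}{2\e}+D_n(m_i^\circ,m_i'^\circ)\Big),\qquad\Vc(m)=2^{-n}\sum_i\int|x|^2\,dm_i^\circ.
\]
Let $S_{\e,n}$ be the maximum of $\Theta-\Psi_n-\kappa\Vc(m)-\kappa\Vc(m')$.

Realize an optimal coupling of a maximizer for $S_\e$ on $[0,1]$, and use the dyadic intervals as labels. Then $\Vc(m),\Vc(m')\to0$ by martingale convergence. Jensen's inequality and Lemma~\ref{lem:fourier}(i) give $\liminf S_{\e,n}\ge S_\e$.

Conversely, take any maximizers for $S_{\e,n}$, and a subsequence along which $(t,\mu,t',\mu')$ converges in $W_1$. Let $W$ be the $W_2$ distance between the two limit measures. Average Lemma~\ref{lem:fourier}(iii) over the labels, for a fixed $\psi$ of dyadic period, and let $n\to\infty$. Kantorovich duality is unaffected by restricting to such $\psi$, so $\liminf\Psi_n\ge W^2/2\e$. Since $\Theta$ is upper semicontinuous, the limit point is a maximizer for $S_\e$, and
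\begin{align}\label{eq:small}
\Vc(m)+\Vc(m')\to0,\qquad\limsup_n2^{-n}\sum_i|a_i|^2\le W^2.
\end{align}
In particular $t,t'<T$ for large $n$.

\medskip
\noindent{\it Step 2: Applying Ishii's lemma.}
Let $y(m)$ be the finite vector formed by the differences $\bar m_i-\bar\mu$ and the Fourier coefficients of the $m_i^\circ$ that occur in $D_n$. It is a smooth function of finitely many moments of $m$, and it is invariant under translations. We have
\[
\Psi_n=\frac{|\bar\mu-\bar\mu'|^2}{2\e}+\Psi^\circ_n\big(y(m),y(m')\big)
\]
with $\Psi_n^\circ$ smooth. Define
\[
\hat u(t,z,y)=\sup\{(u-\chi-\kappa\Vc)(t,m):\ \bar\mu=z,\ y(m)=y\},
\]
and define $\hat v$ as the analogous infimum of $v+\chi+\kappa\Vc$. By compactness, $\hat u$ and $-\hat v$ are upper semicontinuous and bounded above, and their finite values are attained. We truncate them from below at a very negative level, which does not affect the maximum points.

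Apply \cite[Theorem 3.2]{CIL} to $\hat u-\hat v-\Psi_n-|t-t'|^2/2\e$ at a maximum point. It gives quadratic polynomials $q_l$ that touch $\hat u$ from above, and $q_l'$ that touch $\hat v$ from below. The touching points and values converge to those of the maximum point. The gradients converge to the corresponding derivatives of the penalization. The Hessians in $z$ converge to matrices $M\le M'$, because the penalization depends on $(z,z')$ only through $z-z'$.

Each $q_l(t,\bar\mu,y(m))+\chi+\kappa\Vc$ is a labelled test function, and a measure attaining $\hat u$ at the touching point gives a contact. The same holds for $-v$. Apply Theorem~\ref{thm:label} and let $l\to\infty$ along a subsequence, using the compactness statement of Section 5.1. We obtain a maximizer $(t,m,t',m')$ for $S_{\e,n}$ at which
\begin{multline}\label{eq:main}
\Gamma\big(\chi_0(t,\mu)+\chi_0(t',\mu')\big)\le\E H(X',\mu',P')-\E H(X,\mu,P)\\
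+\tfrac12\E\Tr\big(\sigma\sigma^\top(X,\mu)N\big)-\tfrac12\E\Tr\big(\sigma\sigma^\top(X',\mu')N'\big)\\
+G\big(M+2\eta(t)I_d\big)-G\big(M'-2\eta(t')I_d\big).
\end{multline}
Here, on label $i$, let $X^\circ=X-\bar m_i$ and $X'^\circ=X'-\bar m_i'$, and let $(f_i,g_i)$ be given by Lemma~\ref{lem:fourier}(ii) at $(m_i^\circ,m_i'^\circ)$. Then
\begin{align*}
P&=a_i/\e+\nabla f_i(X^\circ)-\langle\nabla f_i,m_i^\circ\rangle+2\kappa X^\circ+2\eta(t)X,\\
P'&=a_i/\e+\nabla g_i(X'^\circ)-\langle\nabla g_i,m_i'^\circ\rangle-2\kappa X'^\circ-2\eta(t')X',\\
N&=D^2f_i(X^\circ)+2(\kappa+\eta(t))I_d,\qquad N'=D^2g_i(X'^\circ)-2(\kappa+\eta(t'))I_d.
\end{align*}

\medskip
\noindent{\it Step 3: Conclusion.}
The terms containing $\eta$ contribute at most $C_1(\chi_0(t,\mu)+\chi_0(t',\mu'))$ to the right side of \eqref{eq:main}, where $C_1$ depends only on $\Lambda$ and $d$. We fix $\Gamma=C_1+1$. After removing these terms, the difference of the two values of $G$ is nonpositive.

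On label $i$, replace $(X,P)$ by $(\bar m_i,a_i/\e)$ in $H$, and replace $\sigma(X,\mu)$ by $\sigma(\bar m_i,\mu)$. Do the same for the primed variables. The Hessians of $f_i$ and $g_i$ are bounded by $6/\e$ uniformly in $n$. So, by \eqref{eq:small} and the Cauchy--Schwarz inequality, the error tends to zero as $n\to\infty$. With $\varrho_i=|a_i|+W_1(\mu,\mu')$, Assumption~\ref{ass} and Lemma~\ref{lem:fourier}(ii) now give
\[
2\eta_0\le2^{-n}\sum_i\Big(\Lambda\Big(1+\frac{|a_i|}\e\Big)\varrho_i+\frac{\Lambda^2\varrho_i^2}\e\Big)+2\Lambda^2\kappa+o(1).
\]
Let $n\to\infty$ and use \eqref{eq:small}. We get $2\eta_0\le C(W+W^2/\e+\kappa)$, with $C$ depending only on $\Lambda$. This is false for small $\e$ and $\kappa$.
\end{proof}

\section{Proofs of the criterion and of its applications}\label{s:last}

To prove necessity we exhibit a subsolution that exceeds the solution of the lifted equation at a Dirac mass. Perron's method then turns it into a second solution.

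\begin{proof}[Proof of Theorem~\ref{thm:iff}]
If a test function touches an $L$-Lipschitz function, then $|D_\mu\varphi|\le L$ holds $\mu$-a.e. So we may compose $H$ with the projection on $B_{L+1}$, and Theorem~\ref{thm:comp} shows that (c) implies (a). Clearly (a) implies (b).

Suppose that (c) fails. Then $\sigma=0$. Adding a constant to $H$ and $G$, we may assume that $G(0)=0$. Replacing $u$ by $-u$ if necessary, we may assume that for some convex body $K$ and some interior point $q$,
\[
c^*:=\max_{\Mc(K,q)}\langle H,\nu\rangle>\max_{\Mc_1(K,q)}\langle H,\nu\rangle=:c.
\]
Let $L=\max_K|p|$, and compose $H$ with the projection on $B_L$. On the space $L^2$ over $[0,1]$, the Hamiltonian $\mathbf H(P)=\E H(P)$ is then bounded by some $R$ and is $\Lambda$-Lipschitz for some $\Lambda$. We use the time variable $\tau=T-t$.

\medskip
\noindent{\it Step 1: The lifted semigroup.}
By \cite{CL1,CL2}, the equation
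\begin{align}\label{eq:hilbert}
\pa_\tau w+\mathbf H(Dw)=0\qquad\text{on }(0,\infty)\times L^2
\end{align}
has a unique uniformly continuous viscosity solution $S_\tau g$ for each Lipschitz datum $g$, and comparison holds among uniformly continuous semisolutions. Hence $S_\tau$ commutes with the addition of constants, with translations of $L^2$, and with measure preserving bijections of $[0,1]$. It follows that $S_\tau g$ is $R$-Lipschitz in $\tau$, and that $S_\tau$ preserves each of the following properties:
\begin{align}\label{eq:props}
\begin{gathered}
g\text{ is law invariant},\qquad|g(X)-g(Y)|\le L\,\E|X-Y|,\\
g(X+h)=g(X)+q\cdot h\quad\text{for all }h\in\R^d.
\end{gathered}
\end{align}

Let $w$ be law invariant and Lipschitz. Call $w$ a \emph{weak subsolution} if $a+\mathbf H(P)\le0$ for every Fr\'echet supergradient $(a,P)$ at a point $(\tau,X)$ such that $P$ is a function of $X$. Test functions from above produce such supergradients. If $w$ is affine along translations, as in \eqref{eq:props}, they also satisfy $\Hc\varphi\ge0$, so that $G(\Hc\varphi)\ge0$. Hence a weak subsolution satisfying \eqref{eq:props} defines a subsolution of \eqref{eq:model}. In the same way, a supersolution of \eqref{eq:hilbert} satisfying \eqref{eq:props} defines a supersolution of \eqref{eq:model}.

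\medskip
\noindent{\it Step 2: A spurious subsolution.}
Define
\begin{align*}
g(X)&=\min\{\E[P\cdot X]:\ P\in K\text{ a.s.},\ \E P=q\}\\
&=\max_{z\in\R^d}\Big\{q\cdot z+\E\min_{p\in K}p\cdot(X-z)\Big\}.
\end{align*}
The equality is Lagrange duality, and the maximum is attained because $q$ is interior. The function $g$ is concave and satisfies \eqref{eq:props}. Its supergradients at $X$ are the minimizers $P$. Given an optimal $z$, each minimizer lies in $\pa K$ a.s.\ on $\{X\ne z\}$. If $P$ is a function of $X$, it is constant on $\{X=z\}$, so its law belongs to $\Mc_1(K,q)$. Hence $g-c\tau$ is a weak subsolution.

On the other hand, let the law of $P^*$ attain $c^*$. Then $\E[P^*\cdot X]-c^*\tau$ is a classical solution of \eqref{eq:hilbert} that initially lies above $g$. Therefore
\begin{align}\label{eq:strict}
S_\tau g(0)\le-c^*\tau<-c\tau=g(0)-c\tau\qquad\text{for }\tau>0.
\end{align}

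\medskip
\noindent{\it Step 3: A second solution.}
Let $\Sc$ be the family of weak subsolutions with initial value $g$ that satisfy \eqref{eq:props} at each time and are $R$-Lipschitz in $\tau$. It contains $g-c\tau$. Let $w^*$ be its supremum.

We show that $w^*\in\Sc$. Only the weak subsolution property needs proof. Let $(a,P)$ be a supergradient of $w^*$ at $(\tau,X)$, with $P$ a function of $X$. As usual in Perron's method, the smooth variational principle \cite{BP} gives $w_n\in\Sc$ and supergradients $(a_n,P_n)\to(a,P)$ of $w_n$ at points $(\tau_n,X_n)\to(\tau,X)$, with strong convergence.

The pair $(a_n,\E[P_n|X_n])$ is also a supergradient. Indeed, the argument of Lemma~\ref{lem:jets}(iii) applies by law invariance, since on $[0,1]$ every coupling with $(X_n,P_n)$ is a $W_2$-limit of couplings realized without enlargement. Approximating $P$ by continuous functions of $X$ shows that $\E[P_n|X_n]\to P$. Hence $a+\mathbf H(P)\le0$.

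Next, fix $\tau_0\ge0$ and $\e>0$. For $\tau\ge\tau_0$, replace $w^*(\tau)$ by $\max\{w^*(\tau),\,S_{\tau-\tau_0}w^*(\tau_0)-\e\}$. Nothing changes near $\tau_0$, so the new function is in $\Sc$. By maximality,
\begin{align}\label{eq:superopt}
w^*(\tau_0+s)\ge S_sw^*(\tau_0)\qquad\text{for all }\tau_0,s\ge0.
\end{align}

This makes $w^*$ a supersolution of \eqref{eq:hilbert}. To see it, let $(a,P)$ be a subgradient at $(\tau,X)$, and let $\e>0$. There is $r>0$ such that, with $\psi(\varrho)=\e\varrho+2L(\varrho-r)^+$,
\[
w^*(\tau-s,X+Y)\ge w^*(\tau,X)-(a+\e)s+\E[P\cdot Y]-\psi(\|Y\|_{L^2})
\]
for all $Y$ and all small $s>0$. The function $\E[P\cdot Y]-s\mathbf H(P)-\psi(\|Y\|_{L^2}+\Lambda s)$ of $(s,Y)$ is a subsolution of \eqref{eq:hilbert}. Comparison and \eqref{eq:superopt} give $a+\mathbf H(P)\ge-\e(1+\Lambda)$, as required.

By Step 1, both $w^*(T-t)$ and $S_{T-t}g$ define Lipschitz solutions of \eqref{eq:model} with terminal value $g$. By \eqref{eq:strict} they differ at $\delta_0$ for every $t<T$. So (b) fails.
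\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
Let $q$ be interior to $K$. Let $\ell$ be an affine function that supports the concave envelope of $h$ on $K$ at $q$. The maximizers on the left of \eqref{eq:phase} are exactly the elements of $\Mc(K,q)$ carried by the contact set $\{h=\ell\}\cap K$.

(i) Let $h=H$ or $h=-H$. If $h$ is concave, then $\delta_q$ is a maximizer. If $h$ is convex in some direction, spread each point to the two ends of the chord through it in that direction, keeping the mean. This moves all the mass to $\pa K$ without decreasing the integral. If $h$ is harmonic, use harmonic measure instead. If $\nabla h$ is injective, there is at most one interior contact point, because $\nabla h=\nabla\ell$ at such a point.

(ii) Given a double tangent, take $K=[p_0,p_4]$ and $q=p_2$. The maximizers are carried by the interior and are not Dirac masses, so \eqref{eq:phase} fails. Conversely, suppose that \eqref{eq:phase} fails. Then $q$ is not a contact point, and there are contact points on both sides of $q$. No endpoint of $K$ is a contact point, since together with a contact point on the other side of $q$ it would give a maximizer in $\Mc_1(K,q)$. So $\ell$ is a double tangent.

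(iii) Let $\ell$ support the convex envelope of $H$ on $\R^d$ at a point $q$. By superlinearity, $\{H=\ell\}$ is compact and its convex hull contains $q$. Take $K$ containing this set in its interior. If $-H$ is upper single-phase on $K$, then some element of $\Mc_1(K,q)$ is carried by $\{H=\ell\}$. It must be $\delta_q$, so $H$ equals its convex envelope at $q$. The converse is in (i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Let $u$ be an $L$-Lipschitz solution, with lift $U$. Truncate $H$ outside $B_L$ as above. Since $G=0$, Step 1 of the proof of Theorem~\ref{thm:iff} shows, without the last property in \eqref{eq:props}, that $S_{T-t}U(T,\cdot)$ defines a Lipschitz solution. If $H$ is single-phase, it equals $U$ by Theorem~\ref{thm:iff}. Otherwise there are two Lipschitz solutions with the same terminal value, and at most one of their lifts can solve the equation on $L^2$.
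\end{proof}

\end{document}
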